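# Residual intersections of ideals with sliding depth are Cohen–Macaulay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in a Cohen–Macaulay local ring every residual intersection of an ideal with sliding depth is Cohen–Macaulay. This completes the answer to a 1988 question of Huneke and Ulrich. We also prove the conjecture of Hassanzadeh and Naéliton that such a residual intersection equals the "disguised" residual intersection. Under a weaker hypothesis we compute the depth and the lower local cohomology of every $s$-residual intersection from the original ideal alone, which gives a necessary and sufficient condition for Cohen–Macaulayness. In the graded case we obtain a closed formula for the Hilbert series and a regularity bound.

## 1. Introduction

Let $(R,\mathfrak m)$ be a Cohen–Macaulay (CM) local ring of dimension $d$. Let $I=(\mathbf x)=(x_1,\dots,x_n)$ be a proper ideal of height $g$, and let $s\ge g$. An *$s$-residual intersection* of $I$ is a proper ideal $J=\mathfrak a:I$ with $\mathfrak a=(a_1,\dots,a_s)\subseteq I$ and $\operatorname{ht}J\ge s$. It is *arithmetic* if $I/\mathfrak a$ is cyclic at every prime of height $s$.

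The ideal $I$ satisfies $\mathrm{SD}_k$ if its Koszul homology satisfies
$$\operatorname{depth}H_i(\mathbf x)\ge\min\{d-g,\ d-n+i+k\}\quad\text{for all }i .$$
The condition $\mathrm{SD}_0$ is called *sliding depth*. Huneke and Ulrich [HU, Question 5.7] asked:

> If $I$ is strongly Cohen–Macaulay, or merely has sliding depth, is $R/J$ Cohen–Macaulay for every residual intersection $J$ of $I$?

### Previous results

The early results of Huneke [Hu] and Herzog–Vasconcelos–Villarreal [HVV] assume the condition $G_s$ on local numbers of generators. Huneke and Ulrich [HU] removed it for ideals in a Gorenstein ring that are evenly linked to a strongly CM ideal satisfying $G_\infty$. Without such assumptions, the best known results are as follows.

* Hassanzadeh [Ha1, Theorem 2.11] assumes a partial sliding depth condition, called "$\mathrm{SDC}_1$ at level $\min\{s-g,n-g\}$". He constructs a CM ideal $K\subseteq J$ with the same radical as $J$, later named the disguised residual intersection. He proves $K=J$ when $J$ is **arithmetic**.
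* Hassanzadeh and Naéliton [HN] assume sliding depth **and** $\operatorname{depth}R/I\ge d-s$. They show that $J$ is unmixed, $\mu(\mathfrak a)=s$, $\mathfrak a$ has sliding depth, and $I$ kills the positive Koszul homology of $\mathfrak a$. They conjecture that sliding depth implies $K=J$ [HN, Conjecture 5.9].
* Chardin, Naéliton and Tran [CNT] assume the **stronger condition $\mathrm{SD}_1$**. They prove that $R/J$ is CM, and that its Hilbert series depends only on $I$ and the degrees of the $a_i$. Under $\mathrm{SD}_2$ they also describe the canonical module and the regularity.
* Bouça and Hassanzadeh [BoH] identify $K$ with an explicit ideal $\operatorname{Kitt}(\mathfrak a,I)$. They prove $\operatorname{Kitt}(\mathfrak a,I)=J$ under $\mathrm{SD}_1$, and when $s\le g+1$. Tarasova [Ta] proves this equality under $G_s$ and a residual $S_2$ condition. It fails in general, by an example of Busé and Bouça reported in [HV, §2].

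The sliding depth case is described in [Ha2] as the last unsolved part of the Huneke–Ulrich question.

### New results

Let $K^\bullet(\mathbf x)$ be the cohomological Koszul complex, and put
$$C^j(\mathbf x)=\operatorname{coker}\bigl(K^{j-1}(\mathbf x)\to K^j(\mathbf x)\bigr).$$
We say that $I$ satisfies $(D_m)$ if
$$\operatorname{depth}C^j(\mathbf x)\ge d-j\quad\text{for all }j\le m .$$
By Lemma 2.2 below, this does not depend on the generators. Moreover $(D_g)$ always holds, and sliding depth means that $(D_m)$ holds for all $m$. The hypothesis of [Ha1, Theorem 2.11] is exactly $(D_{s+1})$.

**Theorem A.** *Let $R$ be a CM local ring, and let $J=\mathfrak a:I$ be any $s$-residual intersection of $I$. If $I$ has sliding depth, or only satisfies $(D_{s+1})$, then $R/J$ is Cohen–Macaulay of dimension $d-s$ and $J=\operatorname{Kitt}(\mathfrak a,I)$.*

Thus the arithmetic hypothesis can be deleted from [Ha1, Theorem 2.11(iv)], the Huneke–Ulrich question has an affirmative answer, and [HN, Conjecture 5.9] holds. Theorem A is part of a more precise statement.

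**Theorem B.** *Let $R$ be a CM local ring, and let $J=\mathfrak a:I$ be an $s$-residual intersection of $I$.*

1. *If $I$ satisfies $(D_{s-1})$, then $J=\operatorname{Kitt}(\mathfrak a,I)$, $\mu(\mathfrak a)=s$, and $I\,H_i(a_1,\dots,a_s)=0$ for $i>0$.*
2. *The ideal $I$ satisfies $(D_s)$ if and only if $\mathfrak a$ has sliding depth. In that case $J$ is unmixed of height $s$, and for every prime $\mathfrak p$ of $R$,*
$$H^i_{\mathfrak pR_{\mathfrak p}}\bigl((R/J)_{\mathfrak p}\bigr)\cong H^{i-1}_{\mathfrak pR_{\mathfrak p}}\bigl(C^{s+1}(\mathbf x)_{\mathfrak p}\bigr)\qquad\text{for all } i<\operatorname{ht}\mathfrak p-s .$$
*In particular,*
$$\operatorname{depth}R/J=\min\{d-s,\ 1+\operatorname{depth}C^{s+1}(\mathbf x)\}.$$
3. *The ideal $I$ satisfies $(D_{s+1})$ if and only if $\mathfrak a$ has sliding depth and $R/J$ is Cohen–Macaulay.*

So under $(D_s)$ the depth of $R/J$, its non-CM locus, and the Serre conditions it satisfies are the same for all $s$-residual intersections of $I$.

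The hypothesis of Theorem A is also necessary in the following sense. This extends the characterization of sliding depth obtained under $G_\infty$ in [HVV].

**Corollary C.** *Suppose that $I$ has an $i$-residual intersection for each $i$ with $g\le i\le s$. The following are equivalent.*

1. *The ideal $I$ satisfies $(D_{s+1})$.*
2. *For each $g\le i\le s$, every $i$-residual intersection of $I$ is CM.*
3. *For each $g\le i\le s$, some $i$-residual intersection of $I$ is CM.*

Theorem 4.2 is a version for perfect ideals in arbitrary Noetherian rings. Theorem 5.1 gives the Hilbert series of $R/J$ under $(D_{s-1})$. Theorem 5.2 extends the regularity bound of [Ha1] from $\mathrm{SD}_1$ to $(D_{s+1})$.

### Method

We do not use approximation complexes or canonical modules. We write $I=(\mathbf a,\mathbf f)$ and filter the Koszul complex of $(\mathbf a,\mathbf f)$ by copies of the Koszul complex of $\mathbf a$. This filtration splits away from $V(J)$, and an induction on depth shows that the obstructions supported on $V(J)$ vanish. The ring $R/J$ then appears in a presentation of the top quotient of $C^{s+1}(\mathbf a,\mathbf f)$. The relevance of the Koszul homology of $\mathfrak a$ to this problem was first pointed out in [HN].

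## 2. Koszul complexes

All rings are Noetherian. We set $\operatorname{depth}0=\infty$.

The complex $K(\mathbf x)$ is the exterior algebra on $e_1,\dots,e_n$, whose differential is left multiplication by $\sum x_ie_i$. Write $Z^j,B^j,H^j$ for its cocycles, coboundaries and cohomology, so that $C^j=K^j/B^j$. We have $C^0=R$, $C^n=R/(\mathbf x)$, and $C^j=0$ for $j\notin[0,n]$.

Self-duality identifies $K^j$ with the homological Koszul module $K_{n-j}$. It sends each basis monomial to plus or minus the complementary one, and it identifies $Z^j$ with $Z_{n-j}$ and $H^j$ with $H_{n-j}$. Also $H^j(\mathbf x)=0$ for $j<\operatorname{grade}(\mathbf x)$. See [BrH, §1.6].

Given a second sequence $\mathbf y=y_1,\dots,y_r$, let $E$ be free with basis $\varepsilon_1,\dots,\varepsilon_r$. Then
$$K(\mathbf x,\mathbf y)=K(\mathbf x)\otimes\textstyle\bigwedge E,\qquad \partial=\partial'+\partial'',$$
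where $\partial'$ and $\partial''$ are left multiplication by $\sum x_ie_i$ and $\sum y_k\varepsilon_k$. The map $\partial'$ preserves the $\varepsilon$-degree, and $\partial''$ raises it by one. So $F^p=K(\mathbf x)\otimes\bigwedge^{\ge p}E$ is a subcomplex.

The next lemma is the standard change of basis for redundant generators. We record its effect on the filtration.

**Lemma 2.1.** *Suppose that all $y_k$ lie in $(\mathbf x)$. Then the graded algebra $K(\mathbf x,\mathbf y)$ has an automorphism $\theta$ such that $\partial\theta=\theta\partial'$, and $\theta^{\pm1}(z)\equiv z\pmod{F^{p+1}}$ for all $z\in F^p$. In particular,*
$$C^j(\mathbf x,\mathbf y)\cong\bigoplus_{p\ge0}C^{j-p}(\mathbf x)\otimes\textstyle\bigwedge^pE. \tag{2.1}$$

*Proof.* Write $y_k=\sum_ic_{ki}x_i$. Put $\theta(e_i)=e_i+\sum_kc_{ki}\varepsilon_k$ and $\theta(\varepsilon_k)=\varepsilon_k$. The inverse is given by the same formulas with $-c_{ki}$, and the congruences are clear. Since $\theta(\sum x_ie_i)=\sum x_ie_i+\sum y_k\varepsilon_k$, we have $\partial\theta=\theta\partial'$. ∎

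Now let $R$ be CM local of dimension $d$. For a finitely generated module $M$ put
$$\nu(M)=d-\operatorname{depth}M .$$
We use two standard facts [BrH, 1.2.9 and 1.2.13].

**(P1)** We have $\nu(M\oplus M')=\max\{\nu(M),\nu(M')\}$. For an exact sequence $0\to M'\to M\to M''\to0$,
$$\begin{aligned}
\nu(M)&\le\max\{\nu(M'),\nu(M'')\},\\
\nu(M'')&\le\max\{\nu(M),\nu(M')+1\},\\
\nu(M')&\le\max\{\nu(M),\nu(M'')-1\}.
\end{aligned}$$

**(P2)** If $\mathfrak p\in\operatorname{Ass}M$, then $\operatorname{depth}R_{\mathfrak p}\le\nu(M)$.

In this notation $(D_m)$ says that $\nu(C^j)\le j$ for $j\le m$. Sliding depth says that $\nu(H^j)\le j$ for all $j$. The condition $\mathrm{SD}_1$ says that $\nu(H^j)\le\max\{g,j-1\}$ for all $j$.

The following lemma is essentially known; compare [Ha1, Proposition 2.5] and [HN, Proposition 2.4].

**Lemma 2.2.** *Let $I=(x_1,\dots,x_n)$ have height $g$.*

* (a) *The condition $(D_m)$ does not depend on the generators of $I$.*
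* (b) *The condition $(D_g)$ holds.*
* (c) *The ideal $I$ has sliding depth if and only if $(D_n)$ holds, that is, if and only if $(D_m)$ holds for all $m$.*
* (d) *If $I$ satisfies $\mathrm{SD}_1$, then $\nu(C^j)\le j-1$ for $j>g$.*
* (e) *If $s\ge g\ge1$, the condition "$\mathrm{SDC}_1$ at level $\min\{s-g,n-g\}$" of [Ha1] is equivalent to $(D_{s+1})$.*

*Proof.* (a) Let $\mathbf x$ and $\mathbf y$ both generate $I$. By (2.1), the condition holds for $\mathbf x$ if and only if it holds for $(\mathbf x,\mathbf y)$. The same is true for $\mathbf y$.

(b) For $j\le g$, the complex $0\to K^0\to\dots\to K^j$ is a free resolution of $C^j$.

(c) Consider the exact sequences
$$0\to H^j\to C^j\to B^{j+1}\to0,\qquad 0\to B^{j+1}\to K^{j+1}\to C^{j+1}\to0. \tag{2.2}$$
Suppose that $j\ge0$ and $\nu(C^{j+1})\le j+1$. Then $\nu(B^{j+1})\le j$. Hence $\nu(H^j)\le j$ if and only if $\nu(C^j)\le j$. Descending induction from $j=n$ gives the claim.

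(d) Let $j>g$ and suppose that $\nu(C^{j+1})\le j$. Then (2.2) gives $\nu(B^{j+1})\le j-1$, and so $\nu(C^j)\le j-1$. Again use descending induction.

(e) In cohomological indexing, that condition says $\nu(Z^j)\le j-1$ for $g\le j\le\min\{s,n\}$. For $j\ge1$, the exact sequence
$$0\to Z^j\to K^j\to K^{j+1}\to C^{j+1}\to0$$
shows that $\nu(Z^j)\le j-1$ if and only if $\nu(C^{j+1})\le j+1$. Now use (b) and the vanishing of $C^j$ for $j>n$. ∎

## 3. The filtration

In this section $R$ is any Noetherian ring. Fix sequences $\mathbf a=a_1,\dots,a_s$ and $\mathbf f=f_1,\dots,f_r$, and put
$$\mathfrak a=(\mathbf a),\qquad I=(\mathbf a,\mathbf f),\qquad J=\mathfrak a:I .$$
Let $L=K(\mathbf a,\mathbf f)=K(\mathbf a)\otimes\bigwedge E$, with $\partial=\partial'+\partial''$ and the filtration $F^p$ of Section 2. Put
$$A^q=C^q(\mathbf a),\qquad M^j=C^j(\mathbf a,\mathbf f),\qquad e=e_1\cdots e_s .$$
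Thus $A^s=(R/\mathfrak a)\,e$. Let $F^pM^j$ be the image of $F^pL^j$ in $M^j$.

Call an integer $q$ **good** if no associated prime of $H^q(\mathbf a)$ contains $J$. Negative integers are good.

**Lemma 3.1.** *Let $q$ be good and $p\ge0$. Let $b$ be a coboundary of $L$ that lies in $F^pL^{p+q}$, and let $w$ be its component in $K^q(\mathbf a)\otimes\bigwedge^pE$. Then $w=\partial'v$ for some $v\in K^{q-1}(\mathbf a)\otimes\bigwedge^pE$. Consequently $b-\partial v\in F^{p+1}$.*

*Proof.* Write $b=\partial z$. The component of $\partial b=0$ of $\varepsilon$-degree $p$ is $\partial'w$. So $w$ defines a class
$$[w]\in H^q(\mathbf a)\otimes\textstyle\bigwedge^pE .$$

Let $\mathfrak p$ be a prime not containing $J$. Then all $f_k$ lie in $\mathfrak aR_{\mathfrak p}$, so Lemma 2.1 applies over $R_{\mathfrak p}$. It gives
$$\partial'(\theta^{-1}z)=\theta^{-1}(b)\equiv b\equiv w\pmod{F^{p+1}L_{\mathfrak p}} .$$
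Take components of $\varepsilon$-degree $p$. Since $\partial'$ preserves that degree, $w$ is a $\partial'$-coboundary over $R_{\mathfrak p}$.

Hence the module $R[w]$ is supported in $V(J)$. Any associated prime of $R[w]$ would contain $J$ and be associated to $H^q(\mathbf a)$. Since $q$ is good, $[w]=0$, so $w=\partial'v$. Finally, $b-\partial v=(b-w)-\partial''v$ lies in $F^{p+1}$. ∎

**Proposition 3.2.**

* (a) *If $p=0$, or if $j-p$ is good, then*
$$F^pM^j/F^{p+1}M^j\cong A^{j-p}\otimes\textstyle\bigwedge^pE .$$
* (b) *Put $N=M^{s+1}/F^2M^{s+1}$. There is an exact sequence*
$$0\to R/J\to A^s\otimes E\to N\to0, \tag{3.1}$$
*in which $1$ maps to $e\otimes\sum f_k\varepsilon_k$.*

*Proof.* We have
$$F^pM^j/F^{p+1}M^j\cong F^pL^j\big/\bigl(F^{p+1}L^j+B^j(L)\cap F^pL^j\bigr).$$
This is the quotient of $K^{j-p}(\mathbf a)\otimes\bigwedge^pE$ by the submodule $U$ consisting of the $\varepsilon$-degree $p$ components of the coboundaries that lie in $F^pL^j$.

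(a) Applying $\partial$ to elements of $K^{j-p-1}(\mathbf a)\otimes\bigwedge^pE$ shows that $U\supseteq B^{j-p}(\mathbf a)\otimes\bigwedge^pE$. If $p=0$, equality holds because the $\varepsilon$-degree $0$ component of $\partial z$ is $\partial'z_0$, where $z_0$ is that of $z$. If $j-p$ is good, equality holds by Lemma 3.1.

(b) Since $K^{s+1}(\mathbf a)=0$, we have $L^{s+1}=F^1L^{s+1}$. So $N=F^1M^{s+1}/F^2M^{s+1}$. Write an arbitrary $z\in L^s$ as $ce+z_1+z_2+\cdots$, with $c\in R$ and $z_p$ of $\varepsilon$-degree $p$. The $\varepsilon$-degree $1$ component of $\partial z$ is
$$(-1)^s\,c\,e\otimes\sum_kf_k\varepsilon_k+\partial'z_1 . \tag{3.2}$$
Therefore $N$ is the quotient of $A^s\otimes E\cong(R/\mathfrak a)^r$ by the cyclic submodule generated by $e\otimes\sum f_k\varepsilon_k$. The annihilator of this element is $\mathfrak a:(\mathbf f)=J$. ∎

We recall the definition of $\operatorname{Kitt}(\mathfrak a,I)$ from [BoH]. Take the homological Koszul algebra $K_\bullet$ on any $n$ generators of $I$, and choose $\zeta_1,\dots,\zeta_s\in K_1$ with boundaries $a_1,\dots,a_s$. Then $\operatorname{Kitt}(\mathfrak a,I)\subseteq K_n=R$ is generated by the products $\zeta_{i_1}\cdots\zeta_{i_t}z$, where $t\ge0$ and $z\in Z_{n-t}$. By [BoH, Theorem 1.1], this ideal is independent of all choices, is contained in $J$, and equals the disguised residual intersection.

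**Proposition 3.3.** *If every $q<s$ is good, then $J=\operatorname{Kitt}(\mathfrak a,I)$, and $I\,H^q(\mathbf a)=0$ for $q<s$.*

*Proof.* Let $c\in J$. Then $cf_k\in\mathfrak a$ for all $k$, so we can choose $z_1$ that makes (3.2) vanish. Thus $z=ce+z_1$ satisfies $\partial z\in F^2L^{s+1}$.

Suppose that $\partial z\in F^pL^{s+1}$ with $p\ge2$. The integer $s+1-p$ is less than $s$, hence good. By Lemma 3.1, subtracting from $z$ an element of $\varepsilon$-degree $p$ achieves $\partial z\in F^{p+1}$. This does not change the coefficient of $e$. Since $F^{r+1}=0$, we arrive at a cocycle $z\in L^s$ in which $e$ has coefficient $c$.

Compute $\operatorname{Kitt}(\mathfrak a,I)$ using the generators $(\mathbf a,\mathbf f)$, with $\zeta_i$ the $i$-th basis vector. Under self-duality, $z$ corresponds to a cycle $z^*\in Z_r$ with $\zeta_1\cdots\zeta_sz^*=\pm c$. Hence $c\in\operatorname{Kitt}(\mathfrak a,I)$.

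For the last assertion, $JI\subseteq\mathfrak a$ kills $H^q(\mathbf a)$. So the submodule $I\,H^q(\mathbf a)$ is supported in $V(J)$, and it vanishes when $q$ is good. ∎

## 4. Proofs of the main theorems

Let $R$ be CM local, and let $J=\mathfrak a:I$ be an $s$-residual intersection. We use the notation of Section 3, for any sequence $\mathbf f$ with $I=(\mathbf a,\mathbf f)$.

Every prime $\mathfrak p\supseteq J$ has $\operatorname{depth}R_{\mathfrak p}\ge s$. Since $H^q(\mathbf a)\subseteq A^q$, property (P2) gives:
$$\text{if } q<s\text{ and }\nu(A^q)\le q,\text{ then }q\text{ is good.} \tag{4.1}$$

**Lemma 4.1.** *Let $m\le s$. Then $I$ satisfies $(D_m)$ if and only if $\mathfrak a$ does.*

*Proof.* We use induction on $m$, the case $m<0$ being empty. If either ideal satisfies $(D_m)$, then both satisfy $(D_{m-1})$ by induction. By (4.1), every $q\le m-1$ is then good.

By Proposition 3.2(a), $F^1M^m$ has a finite filtration with factors $A^{m-p}\otimes\bigwedge^pE$ for $p\ge1$. Hence $\nu(F^1M^m)\le m-1$. The case $p=0$ of the same proposition gives an exact sequence
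$$0\to F^1M^m\to M^m\to A^m\to0 . \tag{4.2}$$
By (P1), $\nu(M^m)\le m$ if and only if $\nu(A^m)\le m$. ∎

Suppose that $I$ satisfies $(D_{s-1})$. By Lemma 4.1 and (4.1), every $q<s$ is good and satisfies $\nu(A^q)\le q$. Proposition 3.2(a) then gives
$$\nu(F^pM^j)\le j-p\qquad\text{whenever } j-p\le s-1 . \tag{4.3}$$

**Proof of Theorem B(2).** The ideal $\mathfrak a$ has $s$ generators. By Lemma 2.2(c), it has sliding depth if and only if it satisfies $(D_s)$. By Lemma 4.1, this holds if and only if $I$ satisfies $(D_s)$.

Assume these conditions. Then $\nu(A^s)\le s$. By (3.1) and (P2), every associated prime of $R/J$ has height at most $s$. So $J$ is unmixed of height $s$.

Now take $\mathbf f=\mathbf x$. Let $\mathfrak p$ be a prime of height $h$, and write $\mathcal H^i(X)=H^i_{\mathfrak pR_{\mathfrak p}}(X_{\mathfrak p})$. The standard inequality $\operatorname{depth}X\le\operatorname{depth}X_{\mathfrak p}+\dim R/\mathfrak p$ shows that
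$$\nu(X)\le s\ \Longrightarrow\ \mathcal H^i(X)=0\ \text{ for all } i<h-s .$$
This applies to $A^s\otimes E$, to $F^2M^{s+1}$ by (4.3), and to $C^j(\mathbf x)$ for $j\le s$. For $i<h-s$ we therefore get
$$\mathcal H^i(R/J)\cong\mathcal H^{i-1}(N)\cong\mathcal H^{i-1}(M^{s+1})\cong\mathcal H^{i-1}(C^{s+1}(\mathbf x)).$$
The first isomorphism comes from (3.1), and the second from the definition of $N$. The third holds because, by (2.1), $M^{s+1}$ is the direct sum of $C^{s+1}(\mathbf x)$ and copies of the $C^j(\mathbf x)$ with $j\le s$.

Taking $\mathfrak p=\mathfrak m$ and using $\dim R/J=d-s$ gives the depth formula. ∎

**Proof of Theorem B(3).** By part (2), both sides of the equivalence include $(D_s)$. Under $(D_s)$, the depth formula shows that $R/J$ is CM if and only if $\operatorname{depth}C^{s+1}(\mathbf x)\ge d-s-1$. ∎

**Proof of Theorem B(1).** Every $q<s$ is good, so Proposition 3.3 gives all the assertions except $\mu(\mathfrak a)=s$.

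Since $IJ\subseteq\mathfrak a\subseteq I$, we have $\operatorname{ht}\mathfrak a=g$. This settles the case $s=g$. If $s>g$ and $\mathfrak a$ had $s-1$ generators, then $J$ would be an $(s-1)$-residual intersection. Part (2) would give $\operatorname{ht}J=s-1$, a contradiction. ∎

**Proof of Theorem A.** Combine Theorem B with Lemma 2.2(c). ∎

**Proof of Corollary C.** Theorem A gives (1)⇒(2), and (2)⇒(3) is trivial. Assume (3). The condition $(D_g)$ always holds. If $(D_i)$ holds and $g\le i\le s$, apply Theorem B(2) and B(3) to a CM $i$-residual intersection to get $(D_{i+1})$. Induction gives $(D_{s+1})$. ∎

The same argument works with projective dimension in place of $\nu$. The result may be compared with [Ha2], where perfection is obtained up to radical under related hypotheses.

**Theorem 4.2.** *Let $R$ be any Noetherian ring, and let $\mathfrak a=(a_1,\dots,a_s)\subseteq I=(\mathbf x)$. Suppose that $J=\mathfrak a:I$ is a proper ideal of grade at least $s$, and that $\operatorname{pd}C^j(\mathbf x)\le j$ for all $j\le s+1$. Then $J$ is perfect of grade $s$ and equals $\operatorname{Kitt}(\mathfrak a,I)$.*

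*Proof.* The function $\nu=\operatorname{pd}$, with $\operatorname{pd}0=-\infty$, satisfies (P1). It satisfies (P2) by the Auslander–Buchsbaum formula. These are the only properties of $\nu$ used in Lemma 2.2(a), (4.1), Lemma 4.1 and (4.3).

Hence every $q<s$ is good, and $J=\operatorname{Kitt}(\mathfrak a,I)$. Moreover,
$$\operatorname{pd}A^s\le s,\qquad \operatorname{pd}F^2M^{s+1}\le s-1,\qquad \operatorname{pd}M^{s+1}\le s+1 .$$
So $\operatorname{pd}N\le s+1$, and (3.1) gives $\operatorname{pd}R/J\le s\le\operatorname{grade}J$. ∎

## 5. Hilbert series and regularity

Let $R=\bigoplus_{i\ge0}R_i$ be a graded CM ring with $R_0$ local. Let $\mathfrak m$ be its homogeneous maximal ideal, and let $d=\dim R_{\mathfrak m}$. Depth conditions refer to $R_{\mathfrak m}$.

Let $J=\mathfrak a:I$ be an $s$-residual intersection, with the $x_i$ and $a_i$ homogeneous. Put
$$d_i=\deg x_i,\qquad \alpha_i=\deg a_i,\qquad \sigma=\alpha_1+\dots+\alpha_s .$$
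We grade Koszul complexes by giving the basis vector attached to an element $y$ the degree $-\deg y$. The differentials and the isomorphisms in (2.1) and Proposition 3.2(a) then have degree zero. The sequence (3.1) becomes
$$0\to(R/J)(\sigma)\to A^s\otimes E\to N\to0 . \tag{5.1}$$
Associated primes of graded modules lie in $\mathfrak m$, so goodness can be tested over $R_{\mathfrak m}$.

### The Hilbert series

Suppose that $R_0$ is Artinian, and write $\operatorname{HS}(X)=\sum_i\operatorname{length}(X_i)\,t^i$. Define rational functions $p_j(t)$, which do not involve $\mathfrak a$, by
$$P(u)=\sum_{j\ge0}p_j(t)u^j=\frac{\sum_j\operatorname{HS}(C^j(\mathbf x))\,u^j}{\prod_{i=1}^n(1+t^{-d_i}u)} .$$

**Theorem 5.1.** *If $R_0$ is Artinian and $I$ satisfies $(D_{s-1})$, then*
$$\operatorname{HS}(R/J)=-\sum_{i=0}^{s}p_{i+1}(t)\,\mathsf e_i(t^{\alpha_1},\dots,t^{\alpha_s}),$$
*where $\mathsf e_i$ is the $i$-th elementary symmetric polynomial. In particular, the Hilbert series of $R/J$ depends only on $I$ and the degrees $\alpha_i$.*

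The last assertion was known under hypotheses including $G_s$ [CEU], and under $\mathrm{SD}_1$ [CNT]. For ideals with sliding depth it is the fifth conjecture listed in the introductions of [HN] and [CNT].

*Proof.* Take $\mathbf f=\mathbf x$. Put $\lambda_{\mathbf x}=\prod_i(1+t^{-d_i}u)$ and $\lambda_{\mathbf a}=\prod_i(1+t^{-\alpha_i}u)$. By (2.1), with $\mathbf a$ as the redundant generators,
$$\sum_j\operatorname{HS}(M^j)u^j=\lambda_{\mathbf a}\lambda_{\mathbf x}P(u).$$
Every $q<s$ is good. So Proposition 3.2(a) and (5.1) describe all the factors of the filtration of $M^j$ for $j\le s+1$. They give
$$\sum_j\operatorname{HS}(M^j)u^j\equiv\lambda_{\mathbf x}\sum_{q=0}^s\operatorname{HS}(A^q)u^q-t^{-\sigma}\operatorname{HS}(R/J)\,u^{s+1}\pmod{u^{s+2}} .$$
Divide by $\lambda_{\mathbf x}$ and compare coefficients of $u^{s+1}$:
$$-t^{-\sigma}\operatorname{HS}(R/J)=\sum_{i=0}^sp_{i+1}(t)\,\mathsf e_{s-i}(t^{-\alpha_1},\dots,t^{-\alpha_s}).$$
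Multiplying by $-t^\sigma$ gives the formula. ∎

### Regularity

For a graded module $X$, let $\operatorname{end}X$ and $\operatorname{indeg}X$ be the supremum and infimum of the degrees in which it is nonzero. Thus $\operatorname{end}0=-\infty$. Put
$$a(X)=\operatorname{end}H^{\dim X}_{\mathfrak m}(X),\qquad \operatorname{reg}X=\max_i\{\operatorname{end}H^i_{R_+}(X)+i\}.$$

Assume that $I$ satisfies $(D_{s+1})$, so that $R/J$ is CM. If $R_0$ is Artinian, Theorem 5.1 determines the regularity exactly:
$$\operatorname{reg}R/J=d-s+\deg\operatorname{HS}(R/J),$$
where $\deg$ is the degree of a rational function.

For arbitrary local $R_0$ there is a bound of the type given in [Ha1]. Put
$$\delta=\operatorname{indeg}(I/\mathfrak a),\qquad \rho_j=\operatorname{end}H^{d-j}_{\mathfrak m}(C^j(\mathbf x))\quad(j\le s+1).$$
The numbers $\rho_j$ depend only on $I$, because the summands with $p\ge1$ in (2.1) have depth greater than $d-j$.

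**Theorem 5.2.** *If $I$ satisfies $(D_{s+1})$, then*
$$\rho_{s+1}\ \le\ a(R/J)-\sigma\ \le\ \max\Bigl\{a(R)-(s-g+1)\delta,\ \max_{g<j\le s+1}\bigl(\rho_j-(s+1-j)\delta\bigr)\Bigr\}.$$

*Proof.* Choose homogeneous $\mathbf f$ whose images minimally generate $I/\mathfrak a$. Then $\deg f_k\ge\delta$ for all $k$. Hence $\operatorname{end}(X\otimes E)\le\operatorname{end}X-\delta$ for every graded module $X$. Put $\tau_q=\operatorname{end}H^{d-q}_{\mathfrak m}(A^q)$, so that $\tau_0=a(R)$.

For $1\le q\le g$ we have $H^{q-1}(\mathbf a)=0$, since $\operatorname{ht}\mathfrak a=g$. So the sequence $0\to A^{q-1}\to K^q(\mathbf a)\to A^q\to0$ is exact. It embeds $H^{d-q}_{\mathfrak m}(A^q)$ in $H^{d-q+1}_{\mathfrak m}(A^{q-1})$. Therefore
$$\tau_g\le a(R). \tag{5.2}$$

For $g<q\le s$, the sequence (4.2) gives an exact sequence
$$H^{d-q}_{\mathfrak m}(M^q)\to H^{d-q}_{\mathfrak m}(A^q)\to H^{d-q+1}_{\mathfrak m}(F^1M^q).$$
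By (4.3), $H^{d-q+1}_{\mathfrak m}(F^2M^q)=0$. So the last module embeds in $H^{d-q+1}_{\mathfrak m}(A^{q-1})\otimes E$. Therefore
$$\tau_q\le\max\{\rho_q,\ \tau_{q-1}-\delta\}. \tag{5.3}$$

Finally, $\operatorname{depth}A^s\ge d-s$, so (5.1) gives an exact sequence
$$0\to H^{d-s-1}_{\mathfrak m}(N)\to H^{d-s}_{\mathfrak m}(R/J)(\sigma)\to H^{d-s}_{\mathfrak m}(A^s)\otimes E .$$
By (4.3), $\operatorname{depth}F^2M^{s+1}\ge d-s+1$. So the first module is isomorphic to $H^{d-s-1}_{\mathfrak m}(M^{s+1})$. Therefore
$$\rho_{s+1}\le a(R/J)-\sigma\le\max\{\rho_{s+1},\ \tau_s-\delta\}.$$
Combining this with (5.2) and (5.3) proves the theorem. ∎

By [Ha1, Proposition 3.4], we have $\operatorname{reg}R/J\le a(R/J)+d-s$ and $a(R)+d\le\operatorname{reg}R+\dim R_0$. So Theorem 5.2 bounds the regularity of $R/J$.

Under $\mathrm{SD}_1$, Lemma 2.2(d) gives $\rho_j=-\infty$ for $j>g$. The bound then reduces to that of [Ha1, Theorem 3.6]:
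$$\operatorname{reg}R/J\le\operatorname{reg}R+\dim R_0+\sigma-(s-g+1)\delta-s . \tag{5.4}$$
Example 6.4 shows that under sliding depth the terms $\rho_j$ cannot be omitted.

## 6. Sharpness

None of the three indices in Theorem B can be lowered. In Examples 6.1–6.3 the lowered condition is $(D_g)$, which always holds. Polynomial rings are over a field $k$, and are localized at the origin when a local ring is needed.

**Example 6.1: $(D_{s-2})$ does not imply $J=\operatorname{Kitt}(\mathfrak a,I)$.** The example of Busé and Bouça [HV, §2] is a $4$-residual intersection of the height two ideal $(x_3,x_4)(x_1,\,x_2^2-x_3x_4)$ for which $J\ne\operatorname{Kitt}(\mathfrak a,I)$.

**Example 6.2: $(D_{s-1})$ does not imply $\operatorname{ht}J=s$.** In $k[x,y,z,w]$ take $I=(x,y)\cap(z,w)$ and $\mathfrak a=(xz,\,yw,\,xw+yz)$, so that $g=2$ and $s=3$. The module $I/\mathfrak a$ is generated by the nonzero class of $xw$, which is killed by all four variables. So $J=\mathfrak m$ has height $4$.

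**Example 6.3: $(D_s)$ does not imply that $R/J$ is CM.** Take the same $I$ and $\mathfrak a=(xz,yw)$, so that $s=g=2$. Then $J=(x,w)\cap(y,z)$, and $R/J$ has dimension $2$ and depth $1$.

**Example 6.4: the bound (5.4) fails under sliding depth.** In $k[x,y,z]$ take $I=(x^2,xy,xz)$ and $\mathfrak a=(x^2)$, so that $s=g=1$ and $J=(x)$. Since $(D_1)$ holds and $R/J$ is CM, Theorem B gives $(D_2)$. The conditions on $C^j$ for $j\ge3=d$ are empty, so $I$ has sliding depth.

Here $\sigma=\delta=2$. The right side of (5.4) is $-1$, whereas $\operatorname{reg}R/J=0$. In Theorem 5.2 we have $a(R/J)-\sigma=-4$ and $a(R)-\delta=-5$. That theorem therefore forces $\rho_2=-4$, and both of its inequalities are equalities.

In this example the canonical module of $R/J$ is cyclic, while $I/\mathfrak a$ is not. So the formula $\omega_{R/J}\cong\operatorname{Sym}^{s-g+1}(I/\mathfrak a)$, proved in [CNT] for Gorenstein $R$ under $\mathrm{SD}_2$, does not extend to sliding depth. That formula is the second of the five conjectures listed in [HN] and [CNT]. The other four concern Cohen–Macaulayness, the equality $\mu(\mathfrak a)=s$, unmixedness, and the Hilbert series. They hold for every ideal with sliding depth, by Theorems A, B and 5.1.
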